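\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\V}{\mathsf V}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ft}{\mathfrak t}
\newcommand{\e}{\varepsilon}
\newcommand{\ar}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bad}{\mathsf{Bad}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
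\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The scaling limit of critical GFF clusters in $d>6$]{Critical level set percolation for the GFF in $d>6$: the scaling limit and some consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the critical level set of the metric graph Gaussian free field on $\Z^d$, $d>6$, Ganguly and Jing showed that expected chemical distances are of the order of the squared Euclidean distance, and that the chemical one-arm probability is of order $1/n$. We determine the full scaling limit behind these estimates. In every dimension $d>6$ the critical cluster, with its chemical or resistance metric, its counting measure and its embedding in $\Z^d$, converges to the continuum random tree with its Brownian embedding. This yields limit laws and exact asymptotics of the mean for the point to point and point to boundary chemical distances. It also yields first-order asymptotics for both one-arm probabilities and for the volume tail. We further prove the Alexander--Orbach conjecture for all $d>6$, extending a result of Ganguly and Nam for $d>20$. The main tool is an exact tree expansion obtained by iterating Dynkin's isomorphism.
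\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Above six dimensions, a large critical percolation cluster is expected to look like a critical branching random walk. For bond percolation, this picture was developed at the level of exponents by Aizenman and Newman \cite{AN}, Hara and Slade \cite{HS}, and Kozma and Nachmias \cite{KN1,KN2}, among others. The scaling limit came much later. Blanc-Renaudie and Hutchcroft \cite{BH} recently proved that the cluster converges to the continuum random tree with its Brownian embedding. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} independently found the limit law of the chemical distance, and Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK} obtained convergence of the range and sharp one-arm asymptotics. These works depend on inputs from the lace expansion, which require a large dimension or a spread-out lattice.

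This article concerns a model with long range dependence, the level set of the Gaussian free field (GFF) on the metric graph of $\Z^d$. Lupu \cite{Lu} identified its critical clusters with those of a loop soup and computed the two-point function. Werner \cite{W1} predicted that for $d>6$ they behave like mean field bond percolation clusters. Cai and Ding \cite{CD1} proved that the Euclidean one-arm probability is of order $r^{-2}$, and Rodriguez, Shi and Zhang \cite{RSZ} gave a short proof valid on general graphs. The incipient infinite cluster (IIC) was constructed in \cite{CD2}. Werner \cite{W2} described it explicitly through a switching identity, by which conditioning on a connection amounts to adding a Brownian path. For scaling limits in dimensions three to five, where the picture is entirely different, see \cite{CD3}.

The intrinsic geometry was first studied by Ganguly and Nam \cite{GN}, who proved the Alexander--Orbach conjecture for $d>20$. Ganguly and Jing \cite{GJ} then obtained the following for all $d>6$. Given $0\ar x$, the mean chemical distance from $0$ to $x$ is of order $|x|^2$. Given that $0$ is connected to the boundary of a box of radius $r$, the mean distance to that boundary is at least $cr^2$, and the mean distance to the boundary of a proportionally smaller box is at most $Cr^2$. Finally, the chemical one-arm probability is of order $1/n$. To our knowledge, these quantities have so far been determined only up to constants, and no scaling limit of the cluster of the origin was known for any $d>6$.

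\medskip
\noindent\textbf{Our contributions.} We prove convergence to the Brownian-embedded continuum random tree on the nearest-neighbor lattice in every dimension $d>6$. The estimates of \cite{GJ} just listed thereby become asymptotic equalities. We also extend the Alexander--Orbach conjecture to all $d>6$. We use neither the lace expansion nor any previously known one-arm estimate.

\subsection{Models and notations}
Write $|\cdot|$ for the sup norm, $|\cdot|_2$ for the Euclidean norm, and $\B_r=[-r,r]^d\cap\Z^d$. Let $G(x-y)$ be the Green's function of simple random walk. The metric graph $\widetilde\Z^d$ is obtained by replacing each edge with an interval of length $d$, called a cable. Let $\phi$ be the GFF on $\widetilde\Z^d$ whose covariance on $\Z^d$ is $G$.

An edge is \emph{open} if $\phi$ has no zero on its closed cable. We write $x\ar y$ if $x,y\in\Z^d$ are joined by open edges, and $\cC$ for the cluster of $0$. The cluster of $0$ in the critical level set $\{\phi\ge0\}$ is $\cC$ if $\phi_0>0$ and is empty otherwise, and the sign of $\phi_0$ is independent of $\cC$. So for the level set, the conditional statements below are unchanged and the unconditional ones acquire a factor $1/2$.

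For $p=1,2$ let $D_p(x,y)$ be the infimum of $\sum_e|\theta(e)|^p$ over finitely supported unit flows $\theta$ from $x$ to $y$ on open edges. Then $D_1$ is the chemical distance and $D_2\le D_1$ is the effective resistance. Both are metrics on each cluster, and both decrease when edges are opened. Put $B(0,n)=\{x:D_1(0,x)\le n\}$ and $\partial B(0,n)=\{x:D_1(0,x)=n\}$.

Let $\mathbb K$ be the space of tuples $\cX=(X,D,o,\mu,\Phi)$, up to isomorphism, where $(X,D)$ is a compact metric space, $o\in X$, $\mu$ is a finite measure and $\Phi:X\to\R^d$ is continuous. As in \cite{BCK}, it carries the spatial Gromov--Hausdorff--Prokhorov metric
\[
\Delta(\cX,\cX')=\inf\Big\{d_{\rm P}(\mu,\mu')+\sup_{(x,x')\in\mathcal R}\big(d_Z(x,x')+|\Phi(x)-\Phi'(x')|\big)\Big\}.
\]
The infimum is over isometric embeddings of $X,X'$ in a common space $Z$ and over correspondences $\mathcal R\ni(o,o')$, and $d_{\rm P}$ is the Prokhorov distance in $Z$. Let $\mathbf 0$ be the one-point space with $\mu=0$ and $\Phi=0$.

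The limit is a $\sigma$-finite measure $\N$ on $\mathbb K$; see \cite{LG}. Take an excursion $f$ under It\^o's measure, normalized so that $\{\max f>h\}$ has mass $1/(2h)$. Then $X$ is the real tree with distance $D(s,t)=f(s)+f(t)-2\min_{[s,t]}f$, and $\mu$ is the image of Lebesgue measure. The map $\Phi$ is Brownian motion indexed by $X$, with $\Phi(o)=0$ and covariance $I/d$ per unit length. The measure $\Phi_*\mu$ is the occupation measure of a super-Brownian excursion. We have
\begin{equation}\label{Ntails}
\N(\mu(X)\ge a)=(2\pi a)^{-1/2},\qquad \N(\sup|\Phi|\ge a)=\vartheta a^{-2},
\end{equation}
where $\vartheta=\vartheta(d)\in(0,\infty)$.

\subsection{Main results}
Throughout, $d>6$. The constants $\kappa,v,\rho_1,\rho_2\in(0,\infty)$ depend only on $d$ and are defined in \eqref{rho} and \eqref{constants}. Let $\mu_r$ give mass $1/(vr^4)$ to each vertex of $\cC$, and set
\[
\cX_r=\Big(\cC,\ \frac{D_1}{\rho_1r^2},\ 0,\ \mu_r,\ x\mapsto \frac xr\Big).
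\]

\begin{theorem}\label{main}
For every bounded continuous $F:\mathbb K\to\R$ vanishing in a neighborhood of $\mathbf 0$,
\[
\lim_{r\to\infty}r^2\,\E[F(\cX_r)]=\kappa\,\N[F].
\]
Moreover, for every $\e>0$,
\begin{equation}\label{res}
\lim_{r\to\infty}r^2\,\P\Big(\max_{x,y\in\cC}\Big|\frac{D_1(x,y)}{\rho_1}-\frac{D_2(x,y)}{\rho_2}\Big|>\e r^2\Big)=0 .
\end{equation}
\end{theorem}

In particular, $\cX_r$ converges in law when conditioned on any of the events $|\cC|\ge vr^4$, $0\ar\partial\B_r$ or $\partial B(0,\lceil r^2\rceil)\neq\emptyset$. By \eqref{res}, the limit is the same for the resistance metric.

The next result sharpens each part of \cite[Theorem 1.1]{GJ}. For $\cX\in\mathbb K$ let $H_a=\inf\{D(o,x):|\Phi(x)|\ge a\}$.

\begin{theorem}\label{chem}
\leavevmode
\begin{enumerate}
\item \textbf{Point to point case.} Let $p\in\{1,2\}$ and $|x|\to\infty$. Given $0\ar x$, the ratio $D_p(0,x)/(\rho_p|x|_2^2)$ converges in law to $d/Y$, where $Y$ is chi-squared with $d-2$ degrees of freedom. Also
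\[
\E[D_p(0,x)\mid 0\ar x]\sim\frac{d}{d-4}\,\rho_p|x|_2^2 .
\]
\item \textbf{Point to boundary case.} Let $r\to\infty$ through the integers. Given $0\ar\partial\B_r$, the ratio $D_1(0,\partial\B_r)/(\rho_1r^2)$ converges in law to $H_1$ under $\N(\,\cdot\mid H_1<\infty)$. Also
\[
\E[D_1(0,\partial\B_r)\mid 0\ar\partial\B_r]\sim\rho_1\,\N[H_1\mid H_1<\infty]\,r^2,
\]
and the constant is positive and finite.
\end{enumerate}
\end{theorem}

Likewise, the one-arm estimates of \cite{CD1,GJ} hold with a limiting constant.

\begin{theorem}\label{arms}
As $r,n\to\infty$,
\[
\P(0\ar\partial\B_r)\sim\frac{\kappa\vartheta}{r^2},\qquad
\P(\partial B(0,n)\ne\emptyset)\sim\frac{\kappa\rho_1}{2n},\qquad
\P(|\cC|\ge n)\sim\kappa\sqrt{\frac{v}{2\pi n}} .
\]
\end{theorem}

Our last result concerns the IIC, the local limit of $\cC$ given $0\ar x$ as $|x|\to\infty$.

\begin{theorem}\label{AO}
For simple random walk on the IIC, let $q_n$ be the quenched probability of being at $0$ at time $n$, and let $t_n$ be the quenched mean exit time of $B(0,n)$ from $0$. Almost surely,
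\[
\lim_{n\to\infty}\frac{\log q_{2n}}{\log n}=-\frac23,\qquad \lim_{n\to\infty}\frac{\log t_n}{\log n}=3 .
\]
\end{theorem}

\subsection{Key ideas and ingredients in the proofs}
We start from Werner's switching identity \cite{W2}, in the integrated form that comes from Dynkin's isomorphism. Summing over one point of the cluster amounts to adding a random walk to an independent field. We iterate this. A sum over $k$ points becomes a weighted sum over trees of random walks, placed in an independent field. Unlike the tree expansions of \cite{AN,W1,GN,GJ}, which are inequalities, this expansion is an identity, and it keeps track of the entire configuration.

The independent field joins two points at distance $t$ along the tree with probability $O(t^{1-d/2})$. The expected number of such links passing over a given point is bounded by a multiple of $\sum_t t^{2-d/2}$, which is finite exactly when $d>6$. This has two consequences. The weights in the expansion become local, and average to a constant vertex factor. Also, the walks have a positive density of cut edges, so that $D_1$ and $D_2$ obey a law of large numbers. The second step adapts the use of cut times for the range of a random walk, as in \cite{Cr}.

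Together these give convergence of all moments. As in \cite{ALW,BH}, passing from sampled points to the whole space requires ruling out parts of the cluster with very little mass. We do this with a stretched exponential lower tail for the volume attached to a walk. That estimate also gives a short proof of both one-arm upper bounds.

\subsection{Organization of the article}
Section \ref{pre} collects the inputs and Section \ref{tree} proves the tree expansion. Sections \ref{vol}, \ref{metric} and \ref{mom} treat volumes, distances and moments. Theorem \ref{main} is proved in Section \ref{limit}, Theorems \ref{chem} and \ref{arms} in Section \ref{cons}, and Theorem \ref{AO} in Section \ref{ant}.

\section{Preliminaries}\label{pre}

Constants $c,C$ may change from line to line. They depend on $d$, and on parameters held fixed in the argument at hand. Let $\V=\{e\in\Z^d:|e|_2\le1\}$.

\subsection{Random walk estimates}
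Let $S$ be simple random walk, with transition probabilities $p_n$. We use the local central limit theorem and the bounds $p_n(x)\le Cn^{-d/2}e^{-c|x|^2/n}$ and $G(x)\asymp(1+|x|)^{2-d}$. We also use the following, which hold uniformly in $y$ and $R\ge1$ (see \cite{LL}):
\begin{equation}\label{rw}
\begin{gathered}
\E\,G(y+S_n)\le C(1+n)^{1-d/2},\qquad \sum_n\P(|y+S_n|\le R)\le CR^2,\\
\P(y+S[0,n]\subset\B_R)\le Ce^{-cn/R^2}.
\end{gathered}
\end{equation}

\subsection{Loop soup}
A \emph{field} is a nonnegative continuous function on $\widetilde\Z^d$. An edge is open in a field $\Lambda'$ if $\Lambda'>0$ on its closed cable. This defines clusters $\cC_{\Lambda'}(a)\ni a$ and metrics $D_p^{\Lambda'}$. Adding to a field can only open edges. Our model corresponds to $\Lambda=\phi^2/2$. We need two facts from \cite{Lu}.

First, the $\Lambda$-clusters are finite, and given $\Lambda$ the signs of $\phi$ on them are independent and uniform. Moreover $\P(x\ar y)\le CG(x-y)$, so that
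\begin{equation}\label{first}
\E|\cC\cap\B_R|\le CR^2\qquad(R\ge1).
\end{equation}

Second, $\Lambda$ is the occupation field of a translation invariant Poisson process of loops. For a box $U\subset\Z^d$, the loops in the cables incident to $U$ that avoid $\Z^d\setminus U$ have an occupation field $\Lambda^U\le\Lambda$. It is half the square of the GFF killed on $\Z^d\setminus U$. For $U=\Z^d$ put $\Lambda^U=\Lambda$.

By the second fact, the FKG inequality applies, and disjoint regions contain independent families of loops. Also, a bounded function of $\Lambda$ can be approximated in $L^1$ by a function of the loops contained in a large box. Hence, for bounded measurable $g_i$,
\begin{equation}\label{mix}
\E\prod_{i=1}^l g_i(\Lambda(y_i+\cdot))\longrightarrow\prod_{i=1}^l\E g_i(\Lambda)\qquad\text{as }\min_{i\ne j}|y_i-y_j|\to\infty .
\end{equation}

\subsection{Isomorphism theorem}
Run Brownian motion on $\widetilde\Z^d$ from a lattice point. Its successive lattice points, with immediate repetitions ignored, form a simple random walk $S$. By excursion theory, its local time field splits into pieces $\xi_0,\eta_0,\xi_1,\eta_1,\dots$ as follows.

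The field $\xi_i$ comes from the excursions away from $S_i$ made before the crossing to $S_{i+1}$. It is supported on the cables incident to $S_i$ and vanishes at all other lattice points. The \emph{holding time} $h_i=\xi_i(S_i)$ is exponential with mean one. The field $\eta_i$ comes from the crossing, and is positive exactly in the interior of the crossed cable. Seen from $S_i$, the triples $(\xi_i,S_{i+1}-S_i,\eta_i)$ are i.i.d., and $\xi_i$ is independent of the other two entries.

We call this a \emph{decorated walk}, and always take it independent of the loop soup. Put
\[
L[m,n]=\sum_{i=m}^n\xi_i+\sum_{i=m}^{n-1}\eta_i .
\]
All edges of the path $S[m,n]$ are open in $L[m,n]$.

Dynkin's isomorphism \cite[Theorem 8.1.3]{MR} states that for $a,x\in U$ and bounded measurable $F$, with $\phi^U$ the killed GFF and $S_0=a$,
\begin{equation}\label{dynkin}
\E\big[\phi^U_a\phi^U_xF(\Lambda^U)\big]=\sum_{n\ge0}\E\big[\one\{S_n=x,\ S[0,n]\subset U\}\,F(\Lambda^U+L[0,n])\big].
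\end{equation}
In the usual statement, the right side is an integral against the local time of the Brownian motion at $x$. Since $h_n$ is exponential, the part of that integral coming from the sojourn at $S_n$ equals the $n$th summand.

The following is an integrated form of the switching identity of \cite{W2}.

\begin{lemma}\label{spine}
Let $S_0=a\in U$. Put $\Lambda'=\Lambda^U$ and $w=1$ if $n=0$, and
\[
\Lambda'=\Lambda^U+L[0,n],\qquad w=\frac{\one\{S_n\ne a\}}{2\sqrt{\Lambda'(a)\Lambda'(S_n)}}\le(h_0h_n)^{-1/2}\qquad\text{if }n\ge1 .
\]
Then for every measurable $F\ge0$,
\[
\E\sum_{x\in\cC_{\Lambda^U}(a)}F(x,\Lambda^U)=\sum_{n\ge0}\E\big[\one\{S[0,n]\subset U\}\,w\,F(S_n,\Lambda')\big].
\]
\end{lemma}

\begin{proof}
The term $x=a$ matches the term $n=0$. For $x\neq a$, the conditional expectation of $\sgn(\phi^U_a\phi^U_x)$ given $\Lambda^U$ is $\one\{x\in\cC_{\Lambda^U}(a)\}$. Apply \eqref{dynkin} to truncations of $F(x,\Lambda^U)/(2\sqrt{\Lambda^U(a)\Lambda^U(x)})$ and use monotone convergence.
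\end{proof}

\subsection{Moments of the limit}
Let $\mathfrak T_k$ be the set of trees with a root of degree one, $k$ leaves labelled $1,\dots,k$, and all other vertices of degree three. There are $(2k-3)!!\le2^kk!$ of them, each with $2k-1$ edges.

The \emph{array} $A$ of points $x_1,\dots,x_k$ records their positions and the mutual distances among them and the root. For $\ft\in\mathfrak T_k$ with edge lengths $t$, let $A_{\ft,t}$ be the array of the leaves under the Brownian embedding. Then
\begin{equation}\label{LG}
\N\Big[\int F(A)\,d\mu^{\otimes k}\Big]=4^{k-1}\sum_{\ft\in\mathfrak T_k}\int_{\R_+^{2k-1}}\E[F(A_{\ft,t})]\,dt .
\end{equation}
This follows from \cite[Theorem III.4]{LG}, which gives density $2^{k-1}$ on plane trees, since each $\ft$ has $2^{k-1}$ plane orderings.

Let $F$ be the indicator that all leaves lie in $[-K,K]^d$, and integrate from the leaves towards the root. An edge ending in a leaf gives a function bounded by $C_K(1+|y|)^{2-d}$. Convolution with $|y|^{2-d}$ maps $(1+|y|)^{4-2d}$ to a function bounded by $C(1+|y|)^{2-d}$. So each integral in \eqref{LG} is at most $C_K^k$, and
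\begin{equation}\label{growth}
\N\big[\mu(|\Phi|\le K)^k\big]\le C_K^k\,k! .
\end{equation}

\section{An exact tree expansion}\label{tree}

\subsection{Shapes and weights}
A \emph{shape} $\tau$ with $k$ branches consists of integers $n_1,\dots,n_k\ge0$ and pairs $(u_j,e_j)\in T_{j-1}\times\V$ for $2\le j\le k$. Here
\[
T_j=\{(i,m):1\le i\le j,\ 0\le m\le n_i\}.
\]
We make $T=T_k$ a tree, rooted at $(1,0)$, by joining $(i,m)$ to $(i,m+1)$ and $(j,0)$ to $u_j$. Its graph distance is denoted by $\dist$.

Branch $j$ carries an independent decorated walk of $n_j$ steps, started at $a_1=0$ or at $a_j=S_{u_j}+e_j$. Here $S_u$ is the position of $u\in T$. Let $x_j$ be the endpoint of this walk and $L_j$ its local time field, with $L_j=0$ if $n_j=0$. Put
\[
\Lambda_j=\Lambda+L_j+L_{j+1}+\dots+L_k .
\]

A \emph{port} is a pair $(u,e)\in T\times\V$, and it is \emph{located} at $S_u+e$. It is \emph{active} if $e=0$ or the edge $\{S_u,S_u+e\}$ is open in $\Lambda_1$. Let $N_j$ be the number of active ports in $T_{j-1}\times\V$ that are located in $\cC_{\Lambda_j}(a_j)$. Define
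\[
\chi_j=\frac{\one\{(u_j,e_j)\text{ is active}\}}{N_j},\qquad
w_j=\frac{\one\{x_j\ne a_j\}}{2\sqrt{\Lambda_j(a_j)\Lambda_j(x_j)}},\qquad
W_\tau=\prod_{j\ge1}w_j\prod_{j\ge2}\chi_j,
\]
with $w_j=1$ if $n_j=0$, and $0/0=0$. An active $(u_j,e_j)$ is itself counted by $N_j$, so $\chi_j\le1$. Therefore
\begin{equation}\label{Wbar}
W_\tau\le\overline W:=\prod_{j:\,n_j\ge1}\big(h_{(j,0)}h_{(j,n_j)}\big)^{-1/2},\qquad\E\,\overline W^{3/2}\le C^k .
\end{equation}
The variable $\overline W$ is independent of $\Lambda$ and of the steps of the walks.

We use the following observations constantly, and refer to them as \emph{locality}. An edge that is opened by adding local times is incident to $S_u$ for some $u$ whose local time was added. The local time on the cables incident to $y$ comes only from vertices $u$ with $y\in S_u+\V$.

\begin{proposition}\label{expansion}
For every measurable $F\ge0$,
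\begin{equation}\label{exp1}
\E\sum_{x_1,\dots,x_k\in\cC}F(x_1,\dots,x_k,\Lambda)=\sum_\tau\E\big[W_\tau F(x_1,\dots,x_k,\Lambda_1)\big].
\end{equation}
Next let $U\ni0$ be a box, $n\ge1$ and $\Lambda'=\Lambda^U+L[0,n]$. With $\Lambda^U$ replacing $\Lambda$ in the definitions above,
\begin{multline}\label{exp2}
\E\Big[\one\{S[0,n]\subset U\}\sum_{x_2,\dots,x_k\in\cC_{\Lambda'}(0)}F(x_2,\dots,x_k,\Lambda')\Big]\\
=\sum_{\tau:\,n_1=n}\E\Big[\one\{S(T)\subset U\}\prod_{j\ge2}w_j\chi_j\;F(x_2,\dots,x_k,\Lambda_1)\Big].
\end{multline}
\end{proposition}

\begin{proof}
For $k=1$, \eqref{exp1} is Lemma \ref{spine}. Assume it for $k$, and apply it to the function obtained by summing $F(x_1,\dots,x_k,y,\Lambda)$ over $y\in\cC_\Lambda(0)$. Fix $\tau$ and the decorated walks.

If $W_\tau>0$, all of $S(T)$ lies in $\cC_{\Lambda_1}(0)$. We claim that this cluster is the union of the $\Lambda$-clusters of the active ports. One inclusion is clear. For the other, follow a $\Lambda_1$-open path from a point $y$ to $0$. Stop just before the first edge that is not $\Lambda$-open, or at $0$ if there is none. By locality we have stopped at the location of an active port.

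Let $N(u,e)$ be the number of active ports located in $\cC_\Lambda(S_u+e)$. The claim gives
\[
\sum_{y\in\cC_{\Lambda_1}(0)}F=\sum_{(u,e)\in T\times\V}\frac{\one\{(u,e)\text{ is active}\}}{N(u,e)}\sum_{y\in\cC_\Lambda(S_u+e)}F .
\]
Given the walks, every factor here, and also $W_\tau$, is a function of $\Lambda$. Apply Lemma \ref{spine} with $a=S_u+e$. This adds a branch at $(u_{k+1},e_{k+1})=(u,e)$, multiplies by $w_{k+1}$, and replaces $\Lambda$ by $\Lambda+L_{k+1}$ everywhere. The result is \eqref{exp1} for $k+1$.

The same induction proves \eqref{exp2}, whose case $k=1$ is a tautology. Note that active ports are located in $U$ when $S(T)\subset U$.
\end{proof}

\subsection{Links}
Call $u,u'\in T$ \emph{linked} if some $\Lambda$-cluster meets both $S_u+\V$ and $S_{u'}+\V$. The \emph{length} of the link is $\dist(u,u')$. A vertex $z$ is \emph{$s$-isolated} if there is no link of length at least $s$ whose path in $T$ passes within distance $s$ of $z$.

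\begin{lemma}\label{links}
Fix $k$, and allow branches to be infinite or bi-infinite. For $u,u',z\in T$, finite $T'\subset T$ and $s\ge1$:
\begin{enumerate}
\item $\P(u,u'\text{ are linked})\le C(1+\dist(u,u'))^{1-d/2}$;
\item $\P(\text{some link of length}\ge s\text{ has an end in }T')\le C|T'|s^{2-d/2}$;
\item $\P(z\text{ is not $s$-isolated})\le Cs^{3-d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the walks, the probability in (1) is at most $CG(S_u-S_{u'})$. The difference $S_u-S_{u'}$ is a deterministic shift plus at least $\dist(u,u')-k$ independent steps, so \eqref{rw} gives (1). Spheres in $T$ have at most $C$ vertices, so (2) follows by a union bound. For (3), there are at most $Ct$ relevant pairs at each distance $t\ge s$.
\end{proof}

\section{Local volume estimates}\label{vol}

On each cluster of a field, consider the metric and the balls
\[
\dd(x,y)=\max\big\{D_1(x,y)^{1/2},|x-y|\big\},\qquad Q(x,s)=\{y:\dd(x,y)\le s\}.
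\]
Adjacent vertices are at $\dd$-distance one. Put $\rad\cC=\max_{x\in\cC}\dd(0,x)$. We show that balls of radius $s$ are very unlikely to contain much fewer than $s^4$ vertices.

\begin{lemma}\label{trial}
There are an integer $A$ and a constant $c_0\in(0,1)$ with the following property. Let $t\ge1$ be an integer and $U=\B_{At}$. With probability at least $c_0$, we have $S[0,t^2]\subset U$, and at least $c_0t^4$ vertices are within chemical distance $2t^2$ of $0$ in the field $\Lambda^U+L[0,t^2]$.
\end{lemma}

\begin{proof}
Let $X$ be the number of such vertices, multiplied by $\one\{S[0,t^2]\subset U\}$. In \eqref{exp2} with $k=2$ and $n=t^2$, keep only the shapes with $e_2=0$ and $1\le n_2\le t^2$. For these $D_1^{\Lambda_1}(0,x_2)\le2t^2$, so
\[
\E X\ge\sum_{u_2,\,n_2}\E\big[\one\{S(T)\subset U\}\,w_2\chi_2\big].
\]
For large $A$ we have $\P(S(T)\not\subset U)\le1/8$. Also $\P(x_2=a_2)\le1/(2d)$, and $\Lambda_2(a_2)$ and $\Lambda_2(x_2)$ have means at most $3G(0)/2$.

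By locality and $\Lambda^U\le\Lambda$, the vertex of a port counted by $N_2$ is linked to branch $2$. So Lemma \ref{links} gives
\[
\E N_2\le C\sum_{i,j\ge0}(1+i+j)^{1-d/2}<\infty .
\]
By Markov's inequality each summand in the bound for $\E X$ is at least $c$. Hence $\E X\ge ct^4$.

For the second moment, use \eqref{exp2} with $k=3$, the holding time bound in \eqref{Wbar}, and \eqref{rw}. Counting the choices of $u_2$ and $u_3$ gives
\[
\E X^2\le C\sum_{n_2,n_3\ge0}t^2(t^2+n_2)\,e^{-c(n_2+n_3)/t^2}\le Ct^8 .
\]
The Paley--Zygmund inequality completes the proof.
\end{proof}

\begin{lemma}\label{tail}
Let $s,\lambda>0$ and $\zeta=\min\{n:n\ge s^2\text{ or }|S_n|\ge s\}$. There is an event $\Bad$ with
\[
\P(\Bad)\le C\exp(-c\lambda^{1/8}),
\]
outside which $|Q(0,s)|\ge s^4/\lambda$ in the field $\Lambda+L[0,\zeta]$. It is determined by the loop soup, the path $S[0,\zeta]$, and the fields $\xi_i,\eta_i$ with $1\le i<\zeta$.
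\end{lemma}

\begin{proof}
If $\lambda\ge s^4$, take $\Bad=\emptyset$. If $\lambda$ is below a large constant, take the whole space. Otherwise set
\[
m=\lfloor(c_0\lambda/16)^{1/8}\rfloor,\qquad t=\lfloor s/m^2\rfloor\ge1,\qquad b=At+1 .
\]
Then $c_0t^4\ge s^4/\lambda$. As $m$ is large, also $3b(m+1)<s$ and $2t^2\le s^2/2$.

Let $\sigma_i$ be the first time at which $|S|=3bi$. For $1\le i\le m$, say that trial $i$ succeeds if the event of Lemma \ref{trial} occurs for the walk after time $\sigma_i$ and the box $S_{\sigma_i}+\B_{At}$. This trial is decided before time $\sigma_{i+1}$. It uses only loops in the shell $\{y:||y|-3bi|\le b\}$, and these shells are disjoint. By the strong Markov property, all trials fail with probability at most $(1-c_0)^m$. By \eqref{rw},
\[
\P(\sigma_{m+1}>s^2/2)\le Ce^{-cm^2}.
\]
Let $\Bad$ be the union of these two events. Outside it $\sigma_{m+1}<\zeta$. A successful trial then gives $c_0t^4$ vertices of $\B_s$ within chemical distance $\sigma_{m+1}+2t^2\le s^2$ of $0$.
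\end{proof}

\begin{proposition}\label{mass}
For $1\le R$, $0<s\le R$ and $\lambda\ge1$,
\[
\P\big(\exists\,x\in\cC\cap\B_R:\ \dd(0,x)\ge2s,\ |Q(x,s)|<s^4/\lambda\big)\le CR^2s^{-4}\exp(-c\lambda^{1/8}).
\]
\end{proposition}

\begin{proof}
We first show that for all $s,\lambda>0$,
\begin{equation}\label{thin}
\E\,\#\{y\in\cC\cap\B_R:\dd(0,y)\ge s,\ |Q(y,s)|<s^4/\lambda\}\le CR^2\exp(-c\lambda^{1/8}).
\end{equation}
By translation invariance we may exchange the roles of $0$ and $y$, which replaces $Q(y,s)$ by $Q(0,s)$. Now apply Lemma \ref{spine}. In the field $\Lambda+L[0,n]$, the condition $\dd(0,S_n)\ge s$ forces $n\ge\zeta$. So the left side of \eqref{thin} is at most
\[
\sum_{n\ge1}\E\big[(h_0h_n)^{-1/2};\ \Bad,\ n\ge\zeta,\ |S_n|\le R\big].
\]
The event in the $n$th term is independent of $h_0$ and $h_n$. The strong Markov property at $\zeta$ and \eqref{rw} bound the sum by $CR^2\P(\Bad)$. This proves \eqref{thin}.

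Put $s_j=2^{-j}s$ and $m_j=32^{-j}s^4/\lambda$, and let $x$ be as in the statement. Since balls are nonempty, there is a first $j$ with $|Q(x,s_j)|\ge m_j$, and $j\ge1$. Every $y\in Q(x,s_j)$ lies in $\B_{2R}$ and satisfies $\dd(0,y)\ge s_j$ and
\[
|Q(y,s_j)|\le|Q(x,s_{j-1})|<m_{j-1}=\frac{s_j^4}{2^{j-5}\lambda}.
\]
Thus there are at least $m_j$ vertices with these properties. By \eqref{thin} and Markov's inequality, the probability in question is at most
\[
\sum_{j\ge1}CR^2\,32^j\lambda s^{-4}\exp\big(-c(2^j\lambda)^{1/8}\big).
\]
This gives the claim after decreasing $c$.
\end{proof}

As a consequence we recover the one-arm upper bounds of \cite{CD1} and \cite{GJ} together.

\begin{corollary}\label{radius}
For $r\ge1$ and $\lambda\ge16$,
\[
\P(\rad\cC\ge r)\le Cr^{-2},\qquad \P(\rad\cC\ge r,\ |\cC|<r^4/\lambda)\le Cr^{-2}\exp(-c\lambda^{1/8}).
\]
\end{corollary}

\begin{proof}
If $\rad\cC\ge r$, some $x\in\cC$ has $r\le\dd(0,x)\le2r$. Proposition \ref{mass} with $s=r/2$ and $R=2r$ gives the second bound. It also shows that, outside an event of probability $Cr^{-2}$, the inequality $\rad\cC\ge r$ implies $|\cC\cap\B_{3r}|\ge r^4/16$. By \eqref{first}, the latter has probability at most $Cr^{-2}$.
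\end{proof}

\section{Comparison of the intrinsic metrics with length along the walk}\label{metric}

\subsection{Cut times}
Consider a two-sided decorated walk and the field $\Lambda_\infty=\Lambda+L(-\infty,\infty)$. Shifting time by one step and recentering at $S_1$ preserves the law of the walk and the soup. This shift is mixing. Indeed, it suffices to test functions of finitely many decorated steps and of the loops in a finite box, and $|S_n|\to\infty$. By Kingman's subadditive ergodic theorem, there are constants $\rho_p\in[0,1]$ with
\begin{equation}\label{rho}
n^{-1}D_p^{\Lambda_\infty}(S_0,S_n)\longrightarrow\rho_p\qquad\text{a.s.}
\end{equation}

Let $\mathcal H$ be the graph made of the $\Lambda$-open edges and all edges incident to the walk. It contains every $\Lambda_\infty$-open edge. Call $i$ a \emph{cut time} if, after the edge $\{S_i,S_{i+1}\}$ is deleted, no component of $\mathcal H$ meets both $S(-\infty,i]$ and $S[i+1,\infty)$.

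\begin{lemma}\label{cut}
We have $\P(0\text{ is a cut time})>0$. Consequently $\rho_1,\rho_2>0$.
\end{lemma}

\begin{proof}
Let $\mathbf e$ be a coordinate vector, and condition on $S_i=i\mathbf e$ for $|i|\le m$. Let $E_1$ be the event that no pair $i\le0<j$ with $\max(|i|,j)>m$ is linked. A union bound gives
\[
\P(E_1^c)\le C\sum_{l=0}^m(G*G)((m+l)\mathbf e)+C(G*G*G)(2m\mathbf e)\le Cm^{6-d}.
\]
Fix $m$ so that this is at most $1/2$. Let $E_2$ be the event that every edge incident to $S[-m,m]+\V$ is closed in $\Lambda$. Given the walk, both events are decreasing in the soup. By FKG, $\P(E_1\cap E_2)>0$.

Work on $E_1\cap E_2$. Let $K^-$ and $K^+$ be the unions of the $\Lambda$-clusters meeting $S(-\infty,0]+\V$ and $S[1,\infty)+\V$ respectively. A cluster contained in both is a single vertex of $(i\mathbf e+\V)\cap(j\mathbf e+\V)$ for some $i\le0<j$. Hence $K^-\cap K^+=\{0,\mathbf e\}$.

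By $E_1$, the only $i\le0$ with $S_i\in\mathbf e+\V$ is $i=0$, and the only $j\ge1$ with $S_j\in\V$ is $j=1$. So $K^-\setminus\{\mathbf e\}$ contains the past, is disjoint from the future, and the only edge of $\mathcal H$ leaving it is $\{0,\mathbf e\}$. Thus $0$ is a cut time.

Distinct cut times give distinct edges. A unit flow from $S_0$ to $S_n$ sends one unit through the edge of each cut time in $[0,n)$. By the ergodic theorem, $\rho_p\ge\P(0\text{ is a cut time})$.
\end{proof}

\subsection{Distances in a tree of walks}

\begin{lemma}\label{lln}
For each $r$ let $\tau$ be a shape with a fixed number of branches. Suppose the branches are divided into a bounded number of \emph{segments}, with lengths between $cr^2$ and $Cr^2$, and that each $u_j$ is an endpoint of a segment. Let $z,z'$ be endpoints of segments. Then for $p=1,2$,
\[
\one\{\text{all }(u_j,e_j)\text{ are active}\}\cdot r^{-2}\big|D_p^{\Lambda_1}(S_z,S_{z'})-\rho_p\dist(z,z')\big|\longrightarrow0
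\]
in probability. This remains true if the law of the steps is changed, provided that:
\begin{enumerate}
\item[(A)] the steps of each single segment have a uniformly bounded density with respect to independent uniform steps;
\item[(B)] for every $\e>0$, the probability of a link of length at least $\e r^2$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
For the original law, (A) is trivial and (B) follows from Lemma \ref{links}(2), since $d>6$.

Let $s=\lfloor\e r^2\rfloor$ with $\e$ small. Take a segment on the path from $z$ to $z'$ and identify it with $[0,n]$. Extend its walk to a two-sided walk by fresh decorated steps. Define $\Lambda_\infty$ and $\mathcal H$ from this walk and the same $\Lambda$. By (A), (B), \eqref{rho} and Lemmas \ref{links} and \ref{cut}, the following hold with probability tending to one:
\begin{itemize}
\item there are cut times $i\in[2s,3s]$ and $i'\in[n-3s,n-2s]$;
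\item $|D_p^{\Lambda_\infty}(S_0,S_n)-\rho_pn|\le s$;
\item $T$ has no link of length at least $s$, and the two-sided walk has none with an end in $[0,n]$.
\end{itemize}
Let $b,b'$ be the two cut edges, and let $K$ be the component of $S[i+1,i']$ in $\mathcal H\setminus\{b,b'\}$.

Follow a path in $K$ from any of its vertices towards $S[i+1,i']$. Its first edge that is not $\Lambda$-open is incident to some $S_u\in K$, and $u\in[i+1,i']$ by the cut property. So every vertex of $K$ is in a $\Lambda$-cluster meeting $S[i+1,i']+\V$. It follows that any $u$, in $T$ or in the two-sided walk, for which $S_u+\V$ meets $K$ belongs to $[s,n-s]$. By locality, every edge incident to $K$ has the same state in $\Lambda_1$ and in $\Lambda_\infty$. In particular, $b$ and $b'$ are the only $\Lambda_1$-open edges leaving $K$.

Removing $[i+1,i']$ splits $T$ into two parts $T^-\ni i$ and $T^+\ni i'+1$, whose positions avoid $K$. A $\Lambda_1$-open path from $S(T^-)$ to $S(T^+)$ avoiding $K$ would, by locality, give a link between $T^-$ and $T^+$. There is no such link, as these sets are more than $s$ apart. So every unit flow between $S_z$ and $S_{z'}$ restricts to a unit flow in $K$ between $S_{i+1}$ and $S_{i'}$. The least cost of such a flow in $K$ is
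\[
D_p^{\Lambda_\infty}(S_{i+1},S_{i'})=\rho_pn+O(s).
\]

The sets $K$ of different segments are disjoint, since a common vertex would give a long link. Adding the costs gives $D_p^{\Lambda_1}(S_z,S_{z'})\ge\rho_p\dist(z,z')-Cs$. When all $(u_j,e_j)$ are active, the matching upper bound follows from the triangle inequality, because the remaining pieces of the path in $T$ have total length at most $Cs$. Here $C$ does not depend on $\e$, and we let $\e\to0$.
\end{proof}

\section{The vertex factor and convergence of moments}\label{mom}

Take $\ft\in\mathfrak T_k$, integer edge lengths $m\ge0$, and $e=(e_2,\dots,e_k)\in\V^{k-1}$. Add the leaves of $\ft$ in the order of their labels. The $j$th leaf contributes a path, whose length defines $n_j$ and whose point of attachment defines $u_j$. This produces a shape $\tau(\ft,m,e)$. Every shape arises in this way. A shape that arises with all lengths positive has no other representation.

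For $t\in(0,\infty)^{2k-1}$ put $\tau_r=\tau(\ft,\lfloor r^2t\rfloor,e)$. Call the root, the tips $(j,n_j)$ and the junctions $u_j$ \emph{special}. They are at mutual distances of order $r^2$.

\begin{lemma}\label{vertex}
Let $\alpha=\sqrt{2/(\pi G(0))}$. There are finite numbers $\beta(e)\ge0$ for $e\in\V$, with $\beta(0)>0$, such that for every bounded continuous $g$,
\[
\E\big[W_{\tau_r}\,g(x_1/r,\dots,x_k/r)\big]\longrightarrow\alpha^{k+1}\prod_{j=2}^k\beta(e_j)\cdot\E[g(B_1,\dots,B_k)].
\]
Here $B_1,\dots,B_k$ are the positions of the leaves in $A_{\ft,t}$.
\end{lemma}

\begin{proof}
For special $z$, define
\[
Y_z=\begin{cases}(2\Lambda_1(0))^{-1/2}&\text{if $z$ is the root},\\
(2\Lambda_j(x_j))^{-1/2}&\text{if }z=(j,n_j),\\
\chi_j\,(2\Lambda_j(a_j))^{-1/2}&\text{if }z=u_j .\end{cases}
\]
Then $W_{\tau_r}=\prod_zY_z$ unless some $x_j=a_j$, which has probability $o(1)$. Fix $s\ge1$ and take $r$ large. Define $Y_z^s$ by the same expression after discarding all vertices at distance more than $3s$ from $z$, together with their ports and local times. Both products $\prod_zY_z$ and $\prod_zY_z^s$ are bounded by $\overline W$.

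\smallskip
\emph{Step 1: $Y_z^s=Y_z$ if $z$ is $s$-isolated.} Let $u$ be within distance $s$ of $z$. The local time on the cables incident to $S_u$ comes from vertices linked to $u$. These are within distance $2s$ of $z$, so none of them is discarded. This settles the root and the tips. For $z=u_j$, it remains only to show that $N_j$ is unchanged.

Let $T'$ be the part of $T$ separated from the root by the edge $\{u_j,(j,0)\}$. Let $K$ be the union of the $\Lambda$-clusters meeting $S(T')+\V$. A vertex outside $T'$ on a branch of index at least $j$ is more than $s$ away from $u_j$, so it is not linked to $T'$. Hence no $\Lambda_j$-open edge leaves $K$, and $\cC_{\Lambda_j}(a_j)\subset K$.

Let $(u,e)$ be a port counted by $N_j$. Then $u$ is linked to $T'$, so $\dist(u,u_j)<s$ and the port stays active after discarding. Follow a $\Lambda_j$-open path from $S_u+e$ to $a_j$. If all its edges are $\Lambda$-open, the port is still counted. Otherwise, the first edge that is not $\Lambda$-open is incident to $S_{u'}$ for some $u'\in T'$ linked to $u$. Then $u'$ lies on branch $j$ within distance $s$ of $u_j$. So that edge remains open, and $S_{u'}$ remains joined to $a_j$ along branch $j$. Again the port is still counted. As discarding cannot increase $N_j$, Step 1 is complete.

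By Lemma \ref{links}(3), \eqref{Wbar} and H\"older's inequality,
\begin{equation}\label{localize}
\limsup_{r\to\infty}\E\Big|W_{\tau_r}-\prod_zY_z^s\Big|\le Cs^{(3-d/2)/3}.
\end{equation}

\smallskip
\emph{Step 2: decoupling.} The variable $Y_z^s$ is a function of $\Lambda(S_z+\cdot)$ and of the decorated steps $\Xi_z$ within distance $3s$ of $z$. The $\Xi_z$ are independent, and their laws do not depend on $r$. Condition on all of them. Then the points $S_z/r$ still converge in law to the corresponding points of the Brownian embedding, and these are a.s.\ distinct. By \eqref{mix} and dominated convergence,
\[
\E\Big[\prod_zY^s_z\cdot g(x_1/r,\dots,x_k/r)\Big]\longrightarrow\prod_z\E Y_z^s\cdot\E[g(B_1,\dots,B_k)].
\]

\smallskip
\emph{Step 3: the constants.} For the root, and by reversing the steps also for a tip, $\E Y_z^s$ tends as $s\to\infty$ to
\[
\E\big[(2\Lambda(0)+2L[0,\infty)(0))^{-1/2}\big].
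\]
The variable in parentheses is $G(0)$ times a chi-squared variable with three degrees of freedom, so this limit is $\alpha$.

For a junction with offset $e$, consider a two-sided walk with one infinite branch attached at the port $(0,e)$. Define $Y$ on this tree as above, and put $\beta(e)=\E Y$. Step 1 applies to this tree too. Hence $\P(Y\neq Y^s)\to0$, and $\E Y^s\to\beta(e)$ by domination. For $e=0$ every $Y^s$ is positive, so $\beta(0)>0$. Letting $s\to\infty$ in Step 2 and \eqref{localize} proves the lemma.
\end{proof}

We can now fix the remaining constants:
\begin{equation}\label{constants}
\beta=\sum_{e\in\V}\beta(e),\qquad v=\frac{\alpha\beta}4,\qquad\kappa=\frac{4\alpha}\beta .
\end{equation}
From now on, the array of points in $\cC$ records the positions $x_i/r$ and both rescaled metrics $D_p/(\rho_pr^2)$. Under $\N$, both sets of distance entries are given by $D$.

\begin{proposition}\label{moments}
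Let $F$ be a bounded continuous function of arrays of $k$ points that vanishes unless all positions lie in $[-K,K]^d$. Then
\[
r^2\,\E\int F(A)\,d\mu_r^{\otimes k}\longrightarrow\kappa\,\N\Big[\int F(A)\,d\mu^{\otimes k}\Big].
\]
\end{proposition}

\begin{proof}
By \eqref{exp1}, the left side is $v^{-k}r^{2-4k}\sum_\tau\E[W_\tau F(A)]$, where $A$ is computed in $\Lambda_1$. Writing the sum over lengths as an integral, this equals
\begin{equation}\label{riemann}
v^{-k}\sum_{\ft}\sum_{e}\int_{\R_+^{2k-1}}\E[W_{\tau_r}F(A)]\,dt,
\end{equation}
up to an error caused by shapes with several representations. That error is bounded by the same expression, with $|F|$ in place of $F$, over the region where some coordinate of $t$ is below $r^{-2}$.

For fixed $t$, Lemma \ref{lln} and \eqref{Wbar} allow us to replace the distances in $A$ by those of the tree $\ft$ with lengths $t$. Lemma \ref{vertex} then shows that the integrand tends to
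\[
\alpha^{k+1}\prod_j\beta(e_j)\cdot\E F(A_{\ft,t}).
\]

We next dominate the integrand. By \eqref{Wbar}, its absolute value is at most $C\,\P(x_1,\dots,x_k\in\B_{Kr})$. The Gaussian upper bound gives a constant $C_1$ such that, for all $y\in\Z^d$ and $u>0$,
\[
p_{\lfloor u\rfloor}(y)\le C\,\P\big(B(C_1u)\in y+[-\tfrac12,\tfrac12]^d\big),
\]
where $B(\cdot)$ is Brownian motion with covariance $I/d$. Apply this to every edge of $\ft$. For $r\ge2k$, the integrand is then at most $C$ times the probability that all leaves of $A_{\ft,C_1t}$ lie in $[-K-1,K+1]^d$. By \eqref{LG} and \eqref{growth}, this function of $t$ is integrable.

By dominated convergence the error vanishes and we may pass to the limit in \eqref{riemann}. Since $v^{-k}\alpha^{k+1}\beta^{k-1}=\kappa4^{k-1}$, the result follows from \eqref{LG}.
\end{proof}

\section{The scaling limit}\label{limit}

\begin{proof}[Proof of Theorem \ref{main}]
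Write $\P_r=r^2\P$. Let $M$ be the total mass of $\mu_r$, or of $\mu$ under $\N$. Let $A_j$ be the array of $j$ independent samples from the normalized measure. By Corollary \ref{radius} and \eqref{first}, $\sup_{r\ge1}\P_r(M\ge\eta)<\infty$ for each $\eta>0$.

\smallskip
\emph{Step 1: the mass and the samples.} We claim that
\begin{equation}\label{arrays}
\int g(M,A_j)\,d\P_r\longrightarrow\kappa\,\N[g(M,A_j)]
\end{equation}
for every bounded continuous $g$ that vanishes when $M$ is small.

Let $f:\R^d\to[0,1]$ be continuous, compactly supported, and equal to one on $[-K,K]^d$. Define $(M^f,A_j^f)$ in the same way as $(M,A_j)$, after weighting the measure by $f$ of the position. Let $\nu_r$ be the distribution of this pair under the finite measure $(M^f)^j\,\P_r$. Let $\nu$ be its analogue under $\kappa\N$.

For bounded continuous $\psi\ge0$ and $l\ge0$, Proposition \ref{moments} with $k=j+l$ gives
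\[
\int M^l\psi(A)\,d\nu_r\longrightarrow\int M^l\psi(A)\,d\nu .
\]
By \eqref{growth}, these limits determine the first marginal of $\psi\nu$. So the first marginal of $\psi\nu_r$ converges weakly to it, for every such $\psi$. Hence both marginals of $\nu_r$ are tight, integrals of product functions converge, and $\nu_r\to\nu$ weakly.

Dividing by $M^j$ gives \eqref{arrays} for $(M^f,A^f_j)$. The weight $f$ has no effect unless the space reaches outside $[-K,K]^d$. This has measure $O(K^{-2})$ under both $\P_r$ and $\N$, by Corollary \ref{radius} and \eqref{Ntails}. Letting $K\to\infty$ proves \eqref{arrays}.

\smallskip
\emph{Step 2: small masses.} By the second bound in Corollary \ref{radius}, for every $\e>0$,
\begin{equation}\label{small}
\lim_{\eta\to0}\limsup_{r\to\infty}\P_r(\rad\cC\ge\e r,\ M<\eta)=0 .
\end{equation}

\smallskip
\emph{Step 3: the samples approximate the space.} Let $\cX_r^{(j)}$ be the subspace of $\cX_r$ formed by the root and the $j$ samples, with mass $M/j$ on each sample. Fix $\eta,\delta>0$ and $\e\in(0,1)$, and let $r\ge1/\e$.

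Using Corollary \ref{radius}, \eqref{first} and Proposition \ref{mass}, choose $K$, and then $K'$ and $\lambda$, independently of $r$, so that outside an event of $\P_r$-measure $\delta$,
\[
\cC\subset\B_{Kr},\qquad M\le K',\qquad|Q(x,\e r)|\ge(\e r)^4/\lambda\ \text{ for all $x\in\cC$ with }\dd(0,x)\ge2\e r .
\]
Suppose these hold and $M\ge\eta$. Then every ball $Q(x,6\e r)$ of $\cC$ has mass at least
\[
\theta=\min\{\eta,\ \e^4/(v\lambda)\}.
\]
This is clear if $\dd(0,x)\ge2\e r$. Otherwise, either the ball is all of $\cC$, or it contains $Q(x',\e r)$ for some $x'$ with $2\e r\le\dd(0,x')\le3\e r$.

Take a maximal set of vertices at mutual $\dd$-distances greater than $12\e r$. Its Voronoi cells partition $\cC$ into at most $K'/\theta$ sets, each of mass at least $\theta$ and $\dd$-diameter at most $24\e r$. As $j\to\infty$, with conditional probability tending to one uniformly in $r$, every cell contains a sample and the sampled masses of the cells have total error at most $\e$. In that case
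\begin{equation}\label{good}
\text{the samples are $24\e r$-dense for $\dd$,}\qquad\text{and}\qquad\Delta(\cX_r,\cX_r^{(j)})\le C\e .
\end{equation}
Since $\delta$ was arbitrary,
\begin{equation}\label{net}
\lim_{j\to\infty}\limsup_{r\to\infty}\P_r\big(M\ge\eta,\ \eqref{good}\text{ fails}\big)=0 .
\end{equation}
Under $\N$, the space is compact and $\mu$ has full support. So $\Delta(\cX,\cX^{(j)})\to0$ almost everywhere.

\smallskip
\emph{Step 4: conclusion.} We may assume that $F$ is Lipschitz. This follows from the portmanteau theorem, applied after multiplying the measures by a Lipschitz cutoff vanishing near $\mathbf 0$.

If $F(\cX_r)\ne0$, then $M$ or $r^{-1}\rad\cC$ is bounded below. By \eqref{small}, and since $M>0$ under $\N$, it suffices to treat $F(\cX_r)g(M)$ with $g$ bounded, continuous and zero near $0$. By Step 3, we may replace $\cX_r$ and $\cX$ by $\cX_r^{(j)}$ and $\cX^{(j)}$, with an error that vanishes as $j\to\infty$ and then $\e\to0$. Now $F(\cX^{(j)})$ is a bounded Lipschitz function of $(M,A_j)$ on the set of values that can occur, and it extends to such a function on all arrays. So \eqref{arrays} gives the first assertion.

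The event in \eqref{res} forces $\rad\cC\ge c\sqrt\e\,r$. By \eqref{small} we may therefore restrict it to $\{M\ge\eta\}$. By \eqref{net}, used with a much smaller value of $\e$, and since $D_2\le D_1$, it suffices to compare the two metrics on the samples. This is done by \eqref{arrays}, as the two sets of distance entries agree under $\N$.
\end{proof}

\section{One-arm probabilities and chemical distances}\label{cons}

\begin{proof}[Proof of Theorem \ref{arms}]
The functionals $\sup|\Phi|$, $\sup_xD(o,x)$ and $\mu(X)$ are continuous on $\mathbb K$ and vanish at $\mathbf 0$. Under $\N$ none of them has atoms, and they are at least one on sets of measure $\vartheta$, $1/2$ and $(2\pi)^{-1/2}$ respectively. Apply Theorem \ref{main}, taking $n=\rho_1r^2$ for the second functional and $n=vr^4$ for the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chem}(2)]
We have $D_1(0,\partial\B_r)=\rho_1r^2H_1(\cX_r)$. If $\Delta(\cX,\cX')<\e$, then
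\[
H_{1-\e}(\cX)-2\e\le H_1(\cX')\le H_{1+\e}(\cX)+2\e .
\]
So $H_1:\mathbb K\to[0,\infty]$ is continuous at $\cX$ whenever $a\mapsto H_a(\cX)$ is continuous at $1$. This monotone function has only countably many discontinuities. By Fubini's theorem and scaling, it is continuous at $1$ for $\N$-almost every $\cX$. Also, $\{H_1<\infty\}=\{\sup|\Phi|\ge1\}$ has $\N$-null boundary. Convergence in law now follows from Theorem \ref{main}.

For the mean we prove uniform integrability. Let $K\ge4$ and suppose that $Kr^2\le D_1(0,\partial\B_r)<\infty$. Then some $x\in\cC\cap\B_r$ has $D_1(0,x)\ge Kr^2$. By Proposition \ref{mass}, outside an event of probability $Cr^{-2}\exp(-cK^{1/16})$, we have $|Q(x,r)|\ge r^4/\sqrt K$.

Every $y\in Q(x,r)$ satisfies $|y|\le2r$ and $D_1(0,y)\ge(K-1)r^2$. In Lemma \ref{spine} the chemical distance from $0$ to $S_n$ is at most $n$. So the expected number of vertices with these two properties is at most
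\[
C\sum_{n\ge(K-1)r^2}\P(|S_n|\le2r)\le Cr^2K^{1-d/2}.
\]
Markov's inequality and Theorem \ref{arms} give
\[
\P\big(D_1(0,\partial\B_r)\ge Kr^2\mid0\ar\partial\B_r\big)\le CK^{(3-d)/2}\le CK^{-2}.
\]
Thus the means converge to a finite limit. It is positive because $\Phi$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chem}(1)]
Let $r=|x|_2$, and let $\P^{n,x}$ be the law with the walk conditioned on $S_n=x$. By Lemma \ref{spine}, for $F\ge0$,
\begin{equation}\label{bridge}
\E[F(\Lambda);\,0\ar x]=\sum_{n\ge1}p_n(x)\,\E^{n,x}\big[w\,F(\Lambda+L[0,n])\big].
\end{equation}
Fix $\delta>0$ and consider $n\in[\delta r^2,r^2/\delta]$ of the parity of $x$. Then $p_n(x)\ge cn^{-d/2}$. Hence any given set of at most $\lceil n/2\rceil$ steps has bounded density under $\P^{n,x}$. Dividing the walk into two halves gives condition (A) of Lemma \ref{lln}.

To check (B), consider two times at distance $t$. If $t\le n/2$, they are linked with probability at most $Ct^{1-d/2}$, by the density bound. If $t>n/2$, the probability is at most
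\[
\frac C{p_n(x)}\sum_yp_t(y)G(y)p_{n-t}(x-y)\le C\sum_yG(y)p_{n-t}(x-y)\le CG(x).
\]
Summing over pairs with $t\ge\e r^2$ gives $O(r^{6-d})$. So Lemma \ref{lln} shows that $D_p(0,x)/n\to\rho_p$ in $\P^{n,x}$-probability, where the distance is taken in $\Lambda+L[0,n]$.

We now turn to the weight. For fixed $s$, the first and last $s$ steps are asymptotically independent and uniform, by the local central limit theorem. A fixed vertex $y$ is visited after time $s$ with probability at most
\[
\sum_{i>s}\frac{p_i(y)p_{n-i}(x-y)}{p_n(x)}\le Cs^{1-d/2}+CG(x-y).
\]
The same holds for the reversed walk. Put $\Lambda^*=\Lambda+L[0,\infty)$, for an unconditioned walk. Using \eqref{mix} and $w\le(h_0h_n)^{-1/2}$, we obtain for every function $g$ of the states of finitely many edges
\begin{equation}\label{weight}
\E^{n,x}\big[w\,g(\Lambda+L[0,n])\big]\longrightarrow\alpha\,\E\big[(2\Lambda^*(0))^{-1/2}g(\Lambda^*)\big].
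\end{equation}
In particular $\E^{n,x}w\to\alpha^2$. These limits hold along every sequence of admissible $n$, and hence uniformly.

For the other values of $n$, we use $\E^{n,x}w\le C$ and $D_p(0,x)\le n$. The Gaussian bound gives
\[
\lim_{\delta\to0}\limsup_{r\to\infty}\ r^{d-2}\sum_{n\notin[\delta r^2,\,r^2/\delta]}(1+n/r^2)\,p_n(x)=0 .
\]
By \eqref{bridge}, the conditional law and mean of $D_p(0,x)/(\rho_pr^2)$ therefore have the same limits as those of $n/r^2$, with $n$ drawn from $p_n(x)/G(x)$. By the local central limit theorem, the limit law has density proportional to $t^{-d/2}e^{-d/(2t)}$. This is the law of $d/Y$, and its mean is $d/(d-4)$.
\end{proof}

\section{The Alexander--Orbach conjecture}\label{ant}

By \eqref{bridge} and \eqref{weight}, the IIC is the cluster of $0$ in $\Lambda^*=\Lambda+L[0,\infty)$ under the law with density $\alpha^{-1}(2\Lambda^*(0))^{-1/2}$. This recovers the description in \cite{W2}. By absolute continuity, it suffices to prove Theorem \ref{AO} for $\Lambda^*$ without the density.

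We use the criterion of Barlow, J\'arai, Kumagai and Slade \cite[Theorem 1.5]{BJKS}, as was done in \cite{KN1,GN}. For an infinite random rooted graph of bounded degree, it gives the two limits in Theorem \ref{AO} provided that, for some $q>0$ and all $n,\lambda\ge1$,
\begin{equation}\label{crit}
\P\Big(\lambda^{-1}n^2\le|B(0,n)|\le\lambda n^2,\ \ R_{\rm eff}\big(0,B(0,n)^c\big)\ge\lambda^{-1}n\Big)\ge1-C\lambda^{-q}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{AO}]
View the infinite walk as a shape with one branch. Let $\cK_N$ be the union of the $\Lambda$-clusters of the active ports $(u,e)$ with $u\le N$. Let $\theta\ge2$ and $N\ge8\theta$ be integers. We claim that with probability at least $1-C\theta^{-1/2}$:
\begin{enumerate}
\item[(a)] $\cK_N\subset B(0,3\theta N)$ and $|\cK_N|\le\theta^2N^2$;
\item[(b)] there are at least $cN/\theta$ disjoint sets of at most $C\theta$ edges, each separating $0$ from $\cK_N^c$ in $\Lambda^*$.
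\end{enumerate}

There are at most $CN$ ports with $u\le N$. By Corollary \ref{radius}, with probability at least $1-C/\theta$, the $\Lambda$-cluster of each has $\dd$-radius at most $\sqrt{\theta N}$ around the port. This gives the inclusion in (a). By \eqref{first}, the expectation of $|\cK_N|$ restricted to this event is at most $C\theta N^2$. Markov's inequality gives the rest of (a).

For (b), call the block $[i\theta,(i+1)\theta]$ good if no $u\le i\theta$ is linked to any $u'\ge(i+1)\theta$. By Lemma \ref{links}, a block is bad with probability at most $C\theta^{3-d/2}\le C\theta^{-1/2}$. By Markov's inequality, at least half of the blocks in $[0,N]$ are good, except with probability $C\theta^{-1/2}$.

For a good block, let $\Pi_i$ be the set of edges incident to $S[i\theta,(i+1)\theta]$. An open path from $0$ that avoids $\Pi_i$ stays in $\cK_{i\theta}$. Indeed, suppose it leaves a vertex of $\cK_{i\theta}$ along an edge that is not $\Lambda$-open. That edge is incident to some $S_u$, where $u$ is outside the block and is linked to $[0,i\theta]$. So $u<i\theta$, and both endpoints of the edge lie in $\cK_{i\theta}$. Furthermore, $\Pi_i$ and $\Pi_j$ are disjoint if a good block lies strictly between blocks $i$ and $j$. Taking every second good block proves (b).

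Now fix $n$. With $N$ a large constant multiple of $\theta n$, (b) gives $B(0,n)\subset\cK_N$, and then (a) gives $|B(0,n)|\le C\theta^4n^2$. With $N=\lfloor n/(3\theta)\rfloor$, (a) gives $\cK_N\subset B(0,n)$. The Nash-Williams inequality and (b) then yield
\[
R_{\rm eff}\big(0,B(0,n)^c\big)\ge cN/\theta^2\ge cn/\theta^3 .
\]
If this $N$ is less than $8\theta$, the same bound follows from $R_{\rm eff}\ge1/(2d)$. Finally, Lemma \ref{tail} with $s=\sqrt n$ gives $|B(0,n)|\ge n^2/\theta$, except with probability $C\exp(-c\theta^{1/8})$. Taking $\lambda=C\theta^4$ proves \eqref{crit} with $q=1/8$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

\bibitem{ALW} S. Athreya, W. L\"ohr and A. Winter. The gap between Gromov-vague and Gromov--Hausdorff-vague topology. \emph{Stochastic Process. Appl.} 126, 2016.

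\bibitem{BCK} M. T. Barlow, D. A. Croydon and T. Kumagai. Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree. \emph{Ann. Probab.} 45, 2017.

\bibitem{BJKS} M. T. Barlow, A. A. J\'arai, T. Kumagai and G. Slade. Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Comm. Math. Phys.} 278, 2008.

\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

\bibitem{CCFK} M. Cabezas, D. Croydon, A. Fribergh and N. Kawamoto. Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions. arXiv:2607.24561.

\bibitem{CD1} Z. Cai and J. Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. arXiv:2307.04434.

\bibitem{CD2} Z. Cai and J. Ding. Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709.

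\bibitem{CD3} Z. Cai and J. Ding. Scaling limit of critical loop soup clusters in three, four, and five dimensions. arXiv:2609.08702.

\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Limiting distribution of the chemical distance in high dimensional critical percolation. Preprint, 2025.

\bibitem{Cr} D. A. Croydon. Random walk on the range of random walk. \emph{J. Stat. Phys.} 136, 2009.

\bibitem{GJ} S. Ganguly and K. Jing. Critical level set percolation for the GFF in $d>6$: comparison principles and some consequences. arXiv:2412.17768.

\bibitem{GN} S. Ganguly and K. Nam. The ant on loops: Alexander--Orbach conjecture for the critical level set of the Gaussian free field. arXiv:2403.02318.

\bibitem{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128, 1990.

\bibitem{KN1} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.

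\bibitem{KN2} G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LG} J.-F. Le Gall. \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.

\bibitem{Lu} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

\bibitem{MR} M. B. Marcus and J. Rosen. \emph{Markov Processes, Gaussian Processes, and Local Times}. Cambridge University Press, 2006.

\bibitem{RSZ} P.-F. Rodriguez, J. Shi and W. Zhang. On the one-arm probability for the metric graph Gaussian free field in high dimensions. arXiv:2611.05357.

\bibitem{W1} W. Werner. On clusters of Brownian loops in $d$ dimensions. arXiv:2002.11487.

\bibitem{W2} W. Werner. A switching identity for cable-graph loop soups and Gaussian free fields. arXiv:2502.06754.

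\end{thebibliography}

\end{document}
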